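\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{TT}{Theorem}[section]
\newtheorem{LL}[TT]{Lemma}
\newtheorem{CC}[TT]{Corollary}
\newtheorem{PP}[TT]{Proposition}
\theoremstyle{definition}
\newtheorem{DD}[TT]{Definition}
\newtheorem{RR}[TT]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ba}{\mathbf a}
\numberwithin{equation}{section}

\title{Infinitely many nearby Lagrangians, and a two-loop invariant of families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the cotangent bundle of the four-torus contains infinitely many Hamiltonian isotopy classes of closed exact Lagrangian submanifolds, all diffeomorphic to the zero section. The same holds over $S^1\times Y$ for every closed connected oriented three-manifold $Y$. For $n\geq5$, the $(n-4)$th homotopy group of the space of nearby Lagrangians of the $n$-torus contains free abelian groups of every finite rank.

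The examples have generating functions quadratic at infinity and trivial parametrised Whitehead torsion. We detect them by a theta-graph integral of generating functions, which also constrains Lagrangian monodromy.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

For a closed connected manifold $M$, write $\cL(M)$ for the space of \emph{nearby Lagrangians}, that is, closed connected exact Lagrangian submanifolds of $T^*M$. Its path components are the Hamiltonian isotopy classes, and $\cL_0(M)$ denotes the component of the zero section. The nearby Lagrangian conjecture predicted that $\cL(M)$ is connected, and its strong form that $\cL(M)$ is contractible.

Abouzaid and Kragh \cite{AK} proved that a nearby Lagrangian projects to $M$ by a simple homotopy equivalence. The projections define a map from $\cL(M)$ to the structure space $\cS(M)$ of manifolds with a homotopy equivalence to $M$. Courte and Porcelli \cite{CP} showed that, on finite complexes, the parametrised Whitehead torsion of this map factors through the stable $h$-cobordism space of a point, and that it vanishes when $\chi(M)=0$.

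The conjecture itself was recently disproved in \cite{OAI}, for $M=S^9\times S^{N-1}$ with $N$ large. That example is built from a non-standard family of Waldhausen tubes. Tube obstructions have finite order, because the space of tubes is rationally equivalent to $BO$ by a theorem of B\"okstedt (see \cite[Section 4]{ACGK}). They also vanish for Lagrangians with a generating function quadratic at infinity. The two conjectures could therefore still have held up to finite ambiguity, or for Lagrangians with such a generating function. We show that neither is the case.

\begin{TT}\label{thm:main}
Let $Y$ be a closed connected oriented manifold with $\chi(Y)=0$, and let $M=S^1\times Y$ have dimension $n\geq4$.
\begin{enumerate}
\item If $n=4$, the set $\pi_0\cL(M)$ is infinite.
\item If $n\geq5$, the group $\pi_{n-4}\cL_0(M)$ contains free abelian subgroups of every finite rank.
\end{enumerate}
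The Lagrangians and families representing these classes have generating functions quadratic at infinity, and their images in $\cS(M)$ are trivial.
\end{TT}

The condition on $\chi(Y)$ is automatic when $n$ is even.

\begin{CC}
Each of $T^*T^4$ and $T^*(S^1\times S^3)$ contains infinitely many closed exact Lagrangians which are smoothly isotopic to the zero section and pairwise not Hamiltonian isotopic. The strong nearby Lagrangian conjecture fails for $T^n$ for every $n\geq4$.
\end{CC}

\begin{proof}
The Lagrangians in Theorem \ref{thm:main}(1) are embeddings of $M$ homotopic to the zero section. Homotopic $2$-connected embeddings of a closed $n$-manifold in a $2n$-manifold are isotopic for $n\geq4$ \cite{Hae}.
\end{proof}

We know of no earlier element of infinite order in a homotopy group of $\cL(M)$, and of no earlier cotangent bundle with infinitely many classes of nearby Lagrangians diffeomorphic to the base.

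\begin{RR}
Our method needs a loop of infinite order in $M$, and it starts in degree $n-4$. It says nothing about simply connected manifolds, about $n\leq3$, or about $\pi_0\cL(M)$ for $n\geq5$.
\end{RR}

\subsection{Applications to Lagrangian monodromy}

The tautological bundle over $\cL_0(M)$ is classified by a map to $B\Diff(M)$. On $\pi_1$ this map records the monodromy of a loop of Lagrangians. For tori of dimension at least six, Courte and Porcelli \cite{CP} deduce from their theorem that every monodromy is isotopic to the identity through homeomorphisms. Our invariant gives a constraint in degree $n-3$, beyond the stable range for $h$-cobordisms.

\begin{TT}\label{thm:mono}
For $M$ as in Theorem \ref{thm:main}, the group $\pi_{n-3}B\Diff(M)$ contains a free abelian subgroup of infinite rank which meets the image of $\pi_{n-3}\cL_0(M)$ trivially. For $n=4$ it consists of mapping classes homotopic to the identity, and none of its non-trivial elements is a Lagrangian monodromy.
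\end{TT}

\subsection{The idea, and its sources}

Move the zero section by a Hamiltonian isotopy so that, over a solid torus $U\cong S^1\times\R^{n-1}$, it splits into a cluster of sheets of bounded momentum and other sheets of very large momentum. Apply the cotangent lift of a compactly supported diffeomorphism $\phi$ of $U$ to the cluster alone. The result is our Lagrangian.

To detect it we integrate over theta graphs in $M$. Each of the three faces of the planar theta graph carries a copy of the fibre variable of a generating function, and each edge carries a propagator for a difference function. The three difference functions sum to zero. This forces the integrand to vanish on families of embedded Lagrangians, and so produces a secondary invariant.

For reparametrisations of the zero section, the invariant is symmetric under reversing the loops that bound the faces. For our examples, it is the theta invariant of $\phi$ multiplied by three Lefschetz numbers of the monodromy of the cluster around $S^1$. We choose a monodromy whose Lefschetz numbers differ from those of its inverse.

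Theta-graph invariants of smooth bundles are due to Kontsevich \cite{Kon}. The equivariant version is due to March\'e and Lescop \cite{Les} for three-manifolds and to Watanabe \cite{Wat} for families. That $\pi_{n-4}\Diff_c(U)$ has infinite rank was proved by Budney and Gabai \cite{BG,BG2}; see also \cite{Wat}. Section \ref{sec:borr} uses a Borromean surgery as in \cite{Wat}, and evaluates it by the method of Kuperberg--Thurston \cite{KT} and Lescop. The same groups are used in \cite{T4} to construct symplectic forms on $T^4$. The relation between graph integrals on $M$ and bordered surfaces in $T^*M$ goes back to Witten \cite{Wit} and Fukaya \cite{Fuk}, although we use no holomorphic curves. The invariant of generating functions and the twisting of a cluster are, as far as we know, new.

\section{Families of propagators}\label{sec:prop}

\subsection{Conventions}

From now on $M$ is as in Theorem \ref{thm:main}, with a product metric. Let $\tilde M=\R\times Y$, with first coordinate $\theta$ and deck transformation $t$. Forms in two variables $x,x'\in\tilde M$ are invariant under $t\times t$ and are integrated over the quotient. We write $\theta'=\theta(x')$, and $\omega^c$ for the pullback of $\omega$ by $x'\mapsto t^cx'$. We omit wedge signs. Parameter spaces $B$ are compact oriented manifolds, and data over $B$ are taken constant along a collar of $\partial B$. We put $D=D^{n-3}$.

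Suppose that $\omega$ is closed and that its support leaves every compact set under the flow $\varphi_s$ of a vector field $\xi$. Then
\[
H_\xi\omega=\int_0^\infty\varphi_{-s}^*\iota_\xi\omega\,ds
\]
is a primitive of $\omega$, supported in the forward orbit of $\supp\omega$. We call it the \emph{flow primitive}. Unless stated otherwise, vector fields act on the primed variables.

Let $N$ be divisible by $4$. Write $v=(v_+,v_-)\in\R^N=\R^{N/2}\times\R^{N/2}$ and $Q(v)=|v_+|^2-|v_-|^2$. The letter $\beta$ denotes a top-degree form of integral one supported very near the origin. A form \emph{runs from $v$ to $v'$} if $v_-$ and $v'_+$ are bounded on its support.

The theta graph has \emph{faces} $1,2,3$ and \emph{edges} $12,23,31$. Put $(\mu_1,\mu_2,\mu_3)=(1,0,-1)$ and $\mu_{ij}=\mu_i-\mu_j$. Fix distinct positive integers $k,l$ and set
\[
c_{12}=k,\qquad c_{23}=l,\qquad c_{31}=0,\qquad\text{so that}\qquad\textstyle\sum_e\mu_ec_e=k+l\geq3.
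\]
A \emph{corner} is an ordering $\nu=(e,e',e'')$ of the edges with $31\in\{e,e'\}$. There are four corners. Given one, let $i$ be the face shared by $e$ and $e'$, let $j$ be shared by $e$ and $e''$, and let $o$ be shared by $e'$ and $e''$. Put $c'=c_{e'}-c_e$ and $c''=c_{e''}-c_e$. Then $c''\neq0$, and in all four cases
\begin{equation}\label{eq:corner}
\mu_{e'}c'\geq1.
\end{equation}

\subsection{Systems}

\begin{DD}
A \emph{presystem} over $B$ consists of the following data.
\begin{enumerate}
\item A positive function $\rho$ on $B$, less than $1/4$ and than the injectivity radius, and a Thom form $\Delta$ of the diagonal supported in $\cN=\{d(x,x')<\rho\}\subset B\times\tilde M\times\tilde M$.
\item For each face $i$, a \emph{unit} $\delta_i$. This is a closed $N$-form on $\cN\times\R^N\times\R^N$ which runs from $v_i$ to $v_i'$ and has integral one over $(v_{i,-},v'_{i,+})$. Exchanging primed and unprimed variables gives a form $\bar\delta_i$.
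\item For each edge $ij$, a form $P_{ij}$ in the variables $b,x,x',v_i,v_i',v_j,v_j'$ with
\[
dP_{ij}=\Delta\,\delta_i\,\bar\delta_j.
\]
It runs from $v_i$ to $v_i'$ and from $v_j'$ to $v_j$, and $\mu_{ij}(\theta'-\theta)$ is bounded above on its support.
\end{enumerate}
\end{DD}

If $i$ is a face of the edge $e$, let $\delta_{e,i}$ be the corresponding factor $\delta_i$ or $\bar\delta_i$ of $dP_e$. The \emph{tadpole} of a corner is
\[
\tau_\nu=\int_{v_i,v_i'}\Delta\,\delta_{e,i}\,P_{e'}^{c'}.
\]
It is a form in $b,x,x',v_o,v_o'$. It is closed, since $dP_{e'}^{c'}$ vanishes over $\cN$.

\begin{DD}
A \emph{system} is a presystem together with a primitive $S_\nu$ of each tadpole. We require $S_\nu$ to run in the same direction as $\tau_\nu$ and to be supported in $\cN$, away from its boundary. A system determines the $(n-3)$-form on $B$
\begin{equation}\label{eq:zeta}
\zeta_{k,l}=\int P_{12}^kP_{23}^lP_{31}\;-\;\sum_\nu w_\nu\operatorname{sgn}(\nu)^{n-1}\int S_\nu\,\delta_{e,j}\,P_{e''}^{c''}.
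\end{equation}
Here $w_\nu=1/2$ if $e=31$ and $w_\nu=1$ otherwise, the sign is taken relative to the ordering $(12,23,31)$, and we integrate over all variables except $b$. We call the first term the \emph{theta term} and the others \emph{dumbbells}.
\end{DD}

In each face the factors run in opposite directions, so all fibre variables are bounded on the supports of the integrands. So is $\theta'-\theta$. The integrals are therefore over compact sets.

The form $\zeta_{k,l}$ is closed. Indeed, the dumbbell of $\nu$ has differential $\int dP_e\,P_{e'}^{c'}P_{e''}^{c''}$. After a shift of $x'$ and a reordering, this is the part of the differential of the theta term in which $P_e$ is differentiated. For each $e$ the weights add up to one.

\begin{DD}\label{def:base}
\emph{Base propagators} are forms $p_\pm$ on $B\times\tilde M\times\tilde M$ such that $dp_\pm=\Delta$, the function $\pm(\theta'-\theta)$ is bounded above on $\supp p_\pm$, and $p_\pm^c$ vanishes on $\cN$ whenever $\pm c>0$. We put $p_{12}=p_{23}=p_+$ and $p_{31}=p_-$, and
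\[
\Theta_{k,l}=\int p_+^k\,p_+^l\,p_-=(-1)^{n-1}\Theta_{l,k}.
\]
Suppose that the units are defined for all $x,x'$. Then the tadpoles of $P_{ij}=p_{ij}\delta_i\bar\delta_j$ vanish by \eqref{eq:corner}, and taking $S_\nu=0$ gives a \emph{product system}. For the \emph{standard unit} $\delta^0=\beta(v_-)\beta(v'_+)$ it has $\zeta_{k,l}=\Theta_{k,l}$.
\end{DD}

\begin{LL}\label{lem:conc}
Two presystems over $B$ which agree over $\partial B$ are concordant relative to $\partial B$. Primitives $S_\nu$ at one end extend over the concordance, relative to $\partial B$.
\end{LL}

\begin{proof}
Thom forms and units are unique up to exact forms with the same kind of support, by the Thom isomorphism. This gives concordances of $\Delta$ and $\delta_i$. Interpolate $P_e$ linearly, and correct the resulting closed error by its flow primitive along $-\mu_e\partial_\theta$. The $S_\nu$ extend by the homotopy formula in the concordance direction.
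\end{proof}

\begin{LL}\label{lem:closed}
If $B$ is closed of dimension $n-3$, then $\int_B\zeta_{k,l}=0$ for every system.
\end{LL}

\begin{proof}
Since $\chi(Y)=0$, there is a vector field $\xi_Y$ on $Y$ with no zeros. After scaling, it has no closed orbit of period at most $k+l+1$. For $\rho$ small, put $p_\pm=H_{\mp(\partial_\theta+\xi_Y)}\Delta$ and $P_e=p_e\delta^0\bar\delta^0$. By Lemma \ref{lem:conc} and Stokes' theorem we may assume that this is our presystem, with some primitives $S_\nu$. The theta term vanishes, because $p_+^k$ and $p_-$ have disjoint supports. The dumbbells vanish, because $p_\pm^{c''}=0$ on $\cN$.
\end{proof}

\subsection{Adapted systems}

Let $\lambda$ be a positive function on $B$. Consider families of functions $f_1,f_2,f_3$ on $\tilde M\times\R^N$ such that $f_i-Q-\lambda\mu_i\theta$ is $t$-invariant and bounded with all its derivatives. Their \emph{difference functions} are $K_{ij}=f_i(x,v_i)-f_j(x,v_j)$, where for $i=j$ we use two copies of the fibre variable.

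\begin{DD}
The triple is \emph{admissible} if, for all $b\in B$:
\begin{enumerate}
\item[(A1)] $K_e$ has no critical points, for each edge $e$;
\item[(A2)] the critical values of each $K_{ii}$ lie in $(-\lambda/8,\lambda/8)$.
\end{enumerate}
\end{DD}

Define the \emph{gains} $g_i=f_i(x',v_i')-f_i(x,v_i)$ and $g_{ij}=g_i-g_j$. For $e=ij$, put $g_{e,i}=g_i$ and $g_{e,j}=-g_j$. Note that
\begin{equation}\label{eq:gain}
g_{12}+g_{23}+g_{31}=0,\qquad g_e^c=g_e+\lambda\mu_ec.
\end{equation}

Let $\xi_i$ be the negative gradient of $g_i|_{x=x'}$, in all its variables. Lift it to $\cN\times\R^{2N}$ by parallel transport, so that it preserves $d(x,x')$. We call $\rho$ \emph{small} if $\xi_i$ decreases $g_i$ at a uniform positive rate wherever $|g_i|\geq\lambda/8$. By (A2), every sufficiently small $\rho$ has this property.

\begin{DD}
Put $\epsilon=\lambda/4$. A system is \emph{adapted} to the triple if $\rho$ is small and the following inequalities hold, uniformly strictly:
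\[
g_i<\epsilon\ \text{ on }\supp\delta_i,\qquad g_e<2\epsilon\ \text{ on }\supp P_e,\qquad g_{e',o}<3\epsilon-\lambda\mu_{e'}c'\ \text{ on }\supp S_\nu.
\]
\end{DD}

\begin{LL}\label{lem:adapted}
An adapted system has $\zeta_{k,l}=0$. For an admissible triple over $B$, adapted systems exist, and any adapted system over $\partial B$ extends to one over $B$.
\end{LL}

\begin{proof}
At a point in the support of any integrand of \eqref{eq:zeta}, add the three relevant inequalities. By \eqref{eq:gain} we get $0<6\epsilon-\lambda(k+l)$, which is false. So every integrand vanishes.

For existence, choose a small $\rho$ and any $\Delta$. Obtain $\delta_i$ by pushing $\delta^0$ along $\xi_i$ for a long time. By (A1) there is a vector field $\xi$ which decreases $K_{ij}$ at a uniform rate, and which equals $-\mu_{ij}\partial_\theta-\nabla(Q(v_i)-Q(v_j))$ when $|v_i|+|v_j|$ is large. Put $P_{ij}=H_\xi(\Delta\delta_i\bar\delta_j)$. The shape of $\xi$ at infinity gives the support conditions of a presystem.

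The first two inequalities imply that the third holds on $\supp\tau_\nu$. By \eqref{eq:corner} its right-hand side is at most $-\lambda/4$. So we can take $S_\nu$ to be the flow primitive of $\tau_\nu$ along whichever of $\pm\xi_o$ decreases $g_{e',o}$.

For the extension statement, it suffices to join two adapted systems for the same triple and the same $\rho$ by an adapted concordance. The difference of their units has a primitive. Pushing this primitive along $\xi_i$, and adding the homotopy term, gives a primitive supported in $\{g_i<\epsilon\}$. This yields a concordance of units. Interpolate $P_e$, and then $S_\nu$, linearly, and correct the closed errors by their flow primitives as above.
\end{proof}

\begin{RR}\label{rem:dumb}
The construction of $S_\nu$ and the vanishing of the dumbbells do not use (A1). They use only (A2), the inequality for the units, and the inequality for $P_e$ over the translates of $\cN$.
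\end{RR}

\begin{DD}
A \emph{filling} of an admissible triple over $\partial D=S^{n-4}$ is a system over $D$ which is adapted over $\partial D$. If a filling exists, we say that $Z_{k,l}$ is defined, and put $Z_{k,l}=\int_D\zeta_{k,l}$.
\end{DD}

\begin{PP}\label{prop:Z}
Suppose that $Z_{k,l}$ is defined for an admissible triple.
\begin{enumerate}
\item It is independent of the filling, and it is defined and takes the same value for any triple homotopic to the given one through admissible triples.
\item It is unchanged by stabilisation, that is, by adding $Q$ in new variables. It is additive under sums of based families.
\item Any presystem over $D$ which is part of an adapted system over $\partial D$ can be completed to a filling.
\end{enumerate}
\end{PP}

\begin{proof}
By Lemma \ref{lem:adapted}, we can attach to a filling a collar with $\zeta_{k,l}=0$ which realises a given homotopy and ends at a given adapted system. Two fillings then glue to a system over $S^{n-3}$, and Lemma \ref{lem:closed} gives (1). For stabilisation, multiply every form by the standard unit in the new variables of each of its faces. For sums, take boundary connected sums of fillings which are constant near the base point. Part (3) follows by attaching a collar and applying Lemma \ref{lem:conc}.
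\end{proof}

\section{Borromean families of diffeomorphisms}\label{sec:borr}

Fix a chart $\R^{n-1}\subset Y$ with coordinate $z$. Let $U_r=S^1\times\{|z|<r\}$, and take the metric to be Euclidean on $U_4$. We lift compactly supported diffeomorphisms of $U_1$ to $\tilde M$ so that they are the identity outside $\tilde U_1$. Base propagators $p^0_\pm$ are \emph{standard} if they are independent of $b$ and supported within distance $1/100$ of $\{x'=x\mp s\partial_\theta:\ s\geq0\}$. The flow primitives $H_{\mp\partial_\theta}\Delta$ are examples.

\begin{TT}\label{thm:borr}
There are classes $\gamma_l\in\pi_{n-4}\Diff_c(U_1)$, $l\geq3$, with the following property. Each finite sum $\sum n_l\gamma_l$ is represented by a family $(\phi_b)_{b\in\partial D}$ for which there are closed forms $\kappa_\pm$ over $D$, supported in $\tilde U_1\times\tilde U_1$, such that for every sufficiently thin Thom form $\Delta$ on $M\times M$ and suitable standard $p^0_\pm$:
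\begin{enumerate}
\item $p_\pm=p^0_\pm+\kappa_\pm$ are base propagators;
\item for $b\in\partial D$ we have $\pm(\theta(\phi_bx')-\theta(\phi_bx))<1/100$ on $\supp p_\pm$;
\item $\int_D\Theta_{1,l}=n_l$ for all $l\geq3$.
\end{enumerate}
\end{TT}

The group $\pi_{n-4}\Diff_c(U_1)$ is abelian also for $n=4$, since supports can be made disjoint.

We use the following identity twice. Let $\eta,\eta'$ be closed forms with $\eta\eta'=0$ and $\deg\eta=1$. Suppose that they have primitives $g,g'$ near a submanifold $A$, and let $\chi$ be a cutoff function equal to $1$ near $A$. Then $\hat\eta=\eta-d(\chi g)$ and $\hat\eta'=\eta'-d(\chi g')$ vanish near $A$, and
\begin{equation}\label{eq:massey}
\hat\eta\hat\eta'=d\omega,\qquad\omega=-\chi g\eta'+\hat\eta\chi g',\qquad\omega=-g\eta'\ \text{ near }A.
\end{equation}

\subsection{A bundle of handlebodies}

Let $A_1\cong D^{n-2}$ and $A_2,A_3\cong D^1$ be standard unlinked proper discs in $D^n$, and let $V$ be the complement of their open tubular neighbourhoods. Then $V$ is a regular neighbourhood of the meridians $\ell_1\cong S^1$ and $\ell_2,\ell_3\cong S^{n-2}$, joined by arcs. Let $\eta_j$ be Thom forms of disjoint half-discs spanning the $A_j$, so that $\eta_j$ is dual to $\ell_j$. Let $\ell_0$ be a point and $\eta_0=1$.

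\begin{LL}\label{lem:V}
There is a $V$-bundle $E_V\to S^{n-3}$, trivialised along its boundary and near a base point $b_0$, with closed forms $\eta_j^E$ which equal $\eta_j$ on these parts and satisfy $\int_{E_V}\eta_1^E\eta_2^E\eta_3^E=\pm1$.
\end{LL}

\begin{proof}
We fix $A_1$ and $A_2$ and move $A_3$ in $D^n\setminus(A_1\cup A_2)\simeq S^1\vee S^{n-2}$. The group $\pi_{n-2}$ of this space is $\Z[X^{\pm1}]$. Any class in it is swept out by a based family of paths over $S^{n-3}$. Generically these paths are embedded, since double points occur in codimension $n-2$. The family can be framed relative to its ends, because its tangent directions give a null-homotopic map $S^{n-2}\to S^{n-1}$.

Take such a family in the class $X$. Forget $A_1$, shrink the result into a half-ball which contains $A_2\cup A_3$ and misses $A_1$, and subtract it from the original family. We obtain a family $A$ of framed arcs in the class $X-1$ which is trivial in $D^n\setminus A_2$. Let $E_V$ be the bundle of complements.

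By this triviality, $\eta_3$ extends as required over the complement of $A_2$ and $A$. The extension can be made to vanish near $A_1$, because the obstruction lies in $H^1(A_1,\partial A_1)=0$.

Near $A\cong S^{n-3}\times D^1$, the forms $\eta_1$ and $\eta_2$ have primitives $g_1$ and $g_2$ which vanish near the ends and near $b_0$. The only obstruction is $\int_A\eta_2$, which is the value of $X-1$ at $X=1$. Put $\eta_j^E=\eta_j-d(\chi g_j)$ for $j=1,2$. By \eqref{eq:massey} and Stokes' theorem, the triple integral is $\pm\int_Ag_1\eta_2$. The function $g_1$ records the sheet of the infinite cyclic cover, so this integral is the derivative of $X-1$ at $X=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:borr}}

\emph{The bundle.} Fix $l\geq3$. Embed $V$ in $\tilde U_{1/2}$, disjointly from its translates, as follows. The spheres $\ell_2$ and $\ell_3$ bound small $(n-1)$-balls $B_2$ and $B_3$, all of whose translates are disjoint. The circle $\ell_1$ crosses $tB_2$, $t^lB_3$, $tB_2$, $t^lB_3$ in this order, with signs $+,+,-,-$, and meets no other translate. All linking numbers between translates of the $\ell_j$ then vanish. Replacing $S^{n-3}\times V$ by $E_V$ gives an $M$-bundle $E\to S^{n-3}$.

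Choose concentric neighbourhoods $V\subset V_1\subset V_2\subset V_3$ in $\tilde U_{1/2}$, still disjoint from their translates. Choose a very thin Thom form $\Delta$, and let $p^0$ be either of $H_{\mp\partial_\theta}\Delta$. Call $c$ \emph{forbidden} if $\pm c>0$. The neighbourhoods of the graphs of forbidden $t^c$ used below can be fixed before $\Delta$ is chosen.

\medskip\noindent\emph{First normalisation.} For $c\neq0$, the form $p^0$ is closed on $V_3\times t^cV_3$, and its periods are linking numbers. So it has a primitive $\alpha_c$ there, which we take to be zero if $p^0$ vanishes there. If $c$ is forbidden, then $p^0$ vanishes near the graph of $t^c$. We can choose $\alpha_c$ to vanish there too, since restriction to the graph is onto on $H^{n-2}$. Cut off the $\alpha_c$ outside $V_2\times t^cV_2$, let $\alpha$ be the sum of all their translates, and put $p^1=p^0-d\alpha$. Then $p^1$ vanishes on $V_2\times t^cV_2$ for all $c\neq0$.

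\medskip\noindent\emph{Second normalisation.} Hodge theory on $V_1$ gives a continuous operator $\mathsf h$ on forms with
\[
1-d\mathsf h-\mathsf hd=\sum_{j=0}^3\eta_j\int_{\ell_j}.
\]
Let $\chi$ be a cutoff function in $V_1$ equal to $1$ near $V$. Let $\mathsf R=1-d\chi\mathsf h-\chi\mathsf hd$, applied on all translates of $V_1$. On $V$, the image of $\mathsf R$ is spanned by the $\eta_j$. Replacing them by the $\eta_j^E$ gives a chain map $\mathsf R_E$ from forms on $\tilde M$ to forms on $\tilde E$. We also have $\mathsf R\otimes\mathsf R=1-d\mathsf H-\mathsf Hd$, where $\mathsf H$ is built from $\chi\mathsf h$ and $\mathsf R$.

Let $\Delta_E$ be a thin Thom form of the fibrewise diagonal of $E$ which equals $\Delta$ away from $V$ and near $b_0$. Then $\Delta_E-(\mathsf R_E\otimes\mathsf R_E)\Delta$ is closed and has compact support in the bundle with fibre $\operatorname{int}(V_2\times V_2)$, up to translation. Near $b_0$ it equals $d\mathsf H\Delta$. The primitive $\mathsf H\Delta$ extends to a compactly supported primitive $\vartheta$ on this bundle. Indeed, the obstruction lies in $H^3_c(\operatorname{int}(V_2\times V_2))$, which vanishes because $H^j_c(\operatorname{int}V_2)=0$ for $j\leq1$. Put
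\[
p^E=(\mathsf R_E\otimes\mathsf R_E)p^1+\vartheta.
\]
Then $dp^E=\Delta_E$. The form $p^E$ vanishes on $V_2\times t^cV_2$ for $c\neq0$, and near the graphs of all forbidden $t^c$.

\medskip\noindent\emph{The integral.} We compute $\int\Theta_{1,l'}$ for $p^E_\pm$ and $l'\geq3$. If both $x$ and $x'$ lie in translates of $V_2$, then two of the three factors vanish. Of the remaining points, only those with $x$ or $x'$ in a translate of $E_V$ contribute, since elsewhere the integrand is independent of $b$.

Suppose that $x'\in E_V$. There
\[
(p^E_e)^{c_e}=\sum_j\pm\,\sigma_{e,j}(x)\,\eta_j^E(x').
\]
Here $\sigma_{e,j}$ is a primitive of a Thom form of $t^{c_e}\ell_j$ which vanishes on all translates of $V_2$ except $t^{c_e}V_2$. The products of the $\eta_j^E$ of degree $2n-3$ have one factor $\eta_1^E$ and two factors of degree $n-2$. So each contribution is a multiple of an integral $\int\sigma\sigma'\sigma''$, whose factors are associated with a translate of $\ell_1$ and two of the spheres.

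This integral is Milnor's triple linking number. To see this, change $\sigma$ by an exact form, keeping it zero near the other two components. By Stokes' theorem the integral is unchanged, since $\sigma'd\sigma''$ and $\sigma''d\sigma'$ vanish. The same applies to $\sigma'$ and $\sigma''$. So we may use compactly supported forms, and take for the two spheres the Thom forms of their balls, modified near the circle as in \eqref{eq:massey}. The integral becomes $\pm\int g\eta'$ over the circle. It is $\pm1$ for the triple $(t^c\ell_1,t^{c+1}\ell_2,t^{c+l}\ell_3)$ and zero for all other triples.

Thus the region $x'\in E_V$ contributes only if $\{0,1,l'\}=\{c,c+1,c+l\}$, that is, only if $l'=l$. It then contributes $\pm1$ by Lemma \ref{lem:V}. For the region $x\in E_V$ the condition is $\{0,-1,-l'\}=\{c,c+1,c+l\}$, which fails because $l'\geq3$. We orient $S^{n-3}$ so that the total is $1$ for $l'=l$.

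\medskip\noindent\emph{Conclusion.} Near $b_0$ we have $p^E=p^0-d(\alpha+\mathsf Hp^1)$. Add $d(\psi(b)(\alpha+\mathsf Hp^1))$, where $\psi$ is a bump function at $b_0$. The new form equals $p^0$ near $b_0$. The integrals are unchanged by Stokes' theorem: the added primitive vanishes near the forbidden graphs, and by \eqref{eq:corner}, wherever one edge is near the diagonal, another is near a forbidden graph. Bundles with such forms can be added by connected sum of their bases, and negated by reversing orientation. This realises any sequence $(n_l)$.

Finally, pull the bundle back to $D\to D/\partial D=S^{n-3}$ and trivialise it, by the identity outside $U_{1/2}$. Over $\partial D$ the trivialisation is a based family $\phi_b$, and there the forms are $(\phi_b\times\phi_b)^*p^0_\pm$. Add a form supported near the diagonal in $U_1\times U_1$, so that the differential becomes $\Delta$. The difference from $p^0_\pm$ is $\kappa_\pm$. To pass to a thinner $\Delta$, add to $p^0_\pm$ another form supported near the diagonal. By \eqref{eq:corner}, neither addition changes $\Theta_{k,l}$. \qed

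\section{Nearby Lagrangians and the theta integral}

\subsection{Marked generating functions}

A \emph{generating function} for $L\in\cL(M)$ is a function $f$ on $M\times\R^N$ such that $f-Q$ is bounded with all its derivatives, $\partial_vf$ vanishes transversely, and $(x,v)\mapsto(x,\partial_xf)$ maps the fibrewise critical locus diffeomorphically onto $L$. We use the following standard result.

\begin{TT}[Homotopy lifting \cite{Sik,Bru,The,EG}]\label{thm:lift}
Let $(L_{b,s})$ be a family of nearby Lagrangians over $B\times[0,1]$, and let $(f_b)$ be a family of generating functions for $(L_{b,0})$. After stabilisation, $(f_b)$ extends to a family of generating functions for $(L_{b,s})$.
\end{TT}

In the proof of \cite{Bru}, one embeds $M$ in a Euclidean space and repeatedly replaces $f$ by $f(x+\xi,v)+H(x+\xi,\eta)-\xi\cdot\eta$, with $H$ compactly supported. This works with parameters and preserves our class of functions. For $H=0$ the result is joined to a stabilisation of $f$ through the functions $f(x+s\xi,v)-\xi\cdot\eta$.

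\begin{DD}
A \emph{marking} of $L$ is a function $u$ without critical points on the cover $\tilde L$ induced from $\tilde M$, such that $u\circ t=u+1$.
\end{DD}

Markings can be transported along isotopies. Given a family of generating functions with markings, extend $u$ to $\tilde M\times\R^N$ so that $u-\theta$ is $t$-invariant and bounded with all its derivatives.

\begin{LL}
The triple $f_i=f+\lambda\mu_iu$ is admissible for all small $\lambda>0$.
\end{LL}

\begin{proof}
Since $L$ is embedded, the critical set of $K=f(x,v)-f(x,v')$ is a Morse--Bott submanifold $\Sigma\cong L$. The function $K_e$ is a perturbation of $K$ whose restriction to $\Sigma$ is $\lambda\mu_eu$, and this has no critical points. So (A1) holds for small $\lambda$. Each $f_i$ generates a Lagrangian close to $L$, hence embedded. So the only critical value of $K_{ii}$ is zero.
\end{proof}

For a family over $S^{n-4}$, we write $Z_{k,l}(f,u)$ for the invariant of this triple. By Proposition \ref{prop:Z}, it depends neither on $\lambda$ nor on the extension of $u$.

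\begin{PP}\label{prop:sym}
Suppose that every $f_b$ generates the zero section and that $Z_{k,l}(f,u)$ is defined. Then
\[
Z_{k,l}(f,u)=Z_{k,l}(Q,u)\qquad\text{and}\qquad Z_{l,k}(f,u)=(-1)^{n-1}Z_{k,l}(f,u).
\]
\end{PP}

\begin{proof}
Regard $u$ as a function on $\tilde M$, and normalise the fibrewise critical value of $f$ to be zero. Put $p_\pm=H_{\mp\nabla u}\Delta$, with $\rho$ very small. Then $p_+^kp_+^lp_-=0$.

Push $\beta(v'_+)$ down the fibrewise gradient flow of $f$ until it is supported in $\{f<\lambda/100\}$. Push $\beta(v_-)$ up until it is supported in $\{f>-\lambda/100\}$. The product of these two forms is a unit defined for all $x,x'$, and the corresponding product system is adapted to $(f,u)$. Undoing the flows gives a concordance of product systems with $\zeta_{k,l}=0$. It ends at the product system $\cP$ with standard units, which is adapted to $(Q,u)$. This proves the first equality, including the statement that either side is defined if the other is.

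Now transform any system by exchanging the faces $1$ and $3$, exchanging $v_+$ with $v_-$ in all variables, and exchanging $\delta$ with $\bar\delta$. This interchanges the edges $12$ and $23$, and turns a system for $(k,l)$ into one for $(l,k)$. It multiplies \eqref{eq:zeta} by $(-1)^{n-1}$, since the $P_e$ have degree congruent to $n-1$ modulo $2$ and $N/2$ is even. It fixes $\cP$. Applying it to a filling of $\cP$ proves the second equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
Let $(\phi_b)$ represent $\sum n_l\gamma_l$ as in Theorem \ref{thm:borr}. The product system of $p_\pm$ is a filling for $(Q,\theta\circ\phi_b)$, so $Z_{1,l}(Q,\theta\circ\phi_b)=n_l$.

Suppose that the class of $(\phi_b)$ in $\pi_{n-4}\Diff(M)=\pi_{n-3}B\Diff(M)$ comes from $\pi_{n-3}\cL_0(M)$. Then the zero section with the markings $\theta\circ\phi_b$ is isotopic, as a family, to the zero section with the marking $\theta$. By Theorem \ref{thm:lift} and Proposition \ref{prop:sym}, we get $n_l=Z_{1,l}(Q,\theta)=0$ for all $l$. Finally, compactly supported diffeomorphisms of $U_1$ are linearly homotopic to the identity.
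\end{proof}

\subsection{Rephrasing Theorem \ref{thm:main}}

In Section \ref{sec:twist} we prove the following.

\begin{TT}\label{thm:twist}
Take finitely many families as in Theorem \ref{thm:borr}, and a compact set $\mathcal B\subset\Diff_c(U_1)$ containing their images. There are nearby Lagrangians $L_\phi$ with marked generating functions $(f_\phi,u_\phi)$, depending smoothly on $\phi\in\mathcal B$, such that:
\begin{enumerate}
\item $L_{\mathrm{id}}\in\cL_0(M)$, and the induced map $\mathcal B\to\cS(M)$ is null-homotopic;
\item for each of the given families and each $l\geq3$, we have $Z_{1,l}=0$ and $Z_{l,1}=m_ln_l$, where $m_l$ is a non-zero integer independent of the family.
\end{enumerate}
\end{TT}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) from Theorem \ref{thm:twist}]
Take families representing $\gamma_3,\dots,\gamma_{r+2}$. Choose $\mathcal B$ large enough that they commute in $\pi_{n-4}\mathcal B$. They give $r$ commuting classes in $\pi_{n-4}\cL_0(M)$.

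Suppose that the combination with coefficients $n_l$ is trivial. By additivity, it has $Z_{1,l}=0$ and $Z_{l,1}=m_ln_l$. Lift a null-homotopy by Theorem \ref{thm:lift}, and transport the markings along it. We reach a family of marked generating functions of the zero section with the same invariants. Proposition \ref{prop:sym} now gives $m_ln_l=0$ for all $l$.
\end{proof}

For $n=4$, the same argument shows that $L_\phi$ is not Hamiltonian isotopic to the zero section unless all $n_l$ vanish. In Section \ref{sec:four} we distinguish the $L_\phi$ from one another.

\section{Generating functions and the twisting of a cluster}\label{sec:twist}

\subsection{A loop of handlebodies}

\begin{LL}\label{lem:W}
There is a compact codimension zero subbundle $W\subset S^1\times\R^{n-1}$ over $S^1$, with connected complement, such that the Lefschetz number $m(a)$ of the $a$th power of its monodromy vanishes exactly when $a=1$.
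\end{LL}

\begin{proof}
Take a regular neighbourhood of three meridians of a round sphere in $\R^3\subset\R^{n-1}$. Rotation through $2\pi/3$ is a loop of such handlebodies. It acts on $H_1=\Z^2$ by $\left(\begin{smallmatrix}0&-1\\1&-1\end{smallmatrix}\right)$. The handlebody is also a neighbourhood of two circles joined by a segment, and turning one circle over is a loop acting by $\operatorname{diag}(1,-1)$. The composite has trace $1$ and determinant $-1$. The traces of its powers are $2,1,3,4,7,\dots$ for $a\geq0$, and $-1,3,-4,7,\dots$ for $a<0$. Only $a=1$ gives trace $1$.
\end{proof}

Write $W=\{h\leq0\}$, where $\{0\leq h\leq3\}$ is a fibrewise collar. Put $W_3=\{h\leq3\}$, and set $h=\infty$ outside $W_3$. Trivialise the infinite cyclic cover of $W_3$ as $\R\times\Phi$, compatibly with the collar. We call $y\in\Phi$ the \emph{flat coordinate}. We write $h(v)$ for $h(\theta,v)$.

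\subsection{The Lagrangians}

Let $G(\theta,v)$ be a compactly supported function on $S^1\times\R^{n-1}$, and consider
\[
f=F+G,\qquad F=|v-z|^2.
\]
This generates the image $L$ of the graph of $dG$ under the shear $z=v+p_z/2$, where $p_z$ is the momentum dual to $z$. So $L$ is embedded, it agrees with the zero section outside a compact set, and scaling $G$ to zero isotopes it to the zero section. Moreover $\theta$ is a marking of $L$, and
\begin{equation}\label{eq:disj}
L\cap(L+s\,d\theta)=\emptyset\qquad\text{for all }s\neq0.
\end{equation}

To work on $M$, use $v-z$ as the fibre variable, and cut off the term $G$ for very large $|z|$. This changes nothing near the fibrewise critical locus. We also add quadratic terms in extra variables, to make the quadratic part equal to $Q$. We suppress these variables. In them, every form below is multiplied by standard units, which changes $\zeta_{k,l}$ at most by a fixed sign.

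Let $C_0\geq1$ bound $|F|$ and $|\partial_\theta F|$ in flat coordinates, for $x\in U_3$ and $h\leq3$. Put $\lambda_0=100C_0$. We now introduce a large parameter $\Lambda$. The letter $C$ denotes constants independent of $\Lambda$, and $o(1)$ refers to $\Lambda\to\infty$.

Fix a smooth convex function $\varrho\geq0$ which vanishes exactly on $(-\infty,0]$. Extend $\varrho(h)$ from $W_3$ to a compactly supported function $G_1$ with no critical points in $\{|v|\leq\Lambda\}\setminus W$. This is possible because a generic extension has finitely many critical points there, and they can be pushed out along arcs in the complement of $W_3$. Put $G=\Lambda'G_1$, with $\Lambda'$ very large compared with $\Lambda$.

In the domain of $K=f(x,v_i)-f(x,v_j)$, consider the sets
\[
\cF=\{x\in U_3,\ \min(h(v_i),h(v_j))\leq2\},\qquad\cK=\{x\in U_3,\ \max(h(v_i),h(v_j))<1\}.
\]
We claim that
\begin{equation}\label{eq:fast}
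|dK|\geq\Lambda\qquad\text{on }\cF\setminus\cK.
\end{equation}
If one of the two variables has $1\leq h\leq3$, differentiate along the collar. Otherwise one of them has $h<1$ and the other, say $v$, lies outside $W_3$. If $|v|\geq\Lambda$, use $\partial_zK=2(v_j-v_i)$. If $|v|\leq\Lambda$, differentiate in $(\theta,v)$, keeping the flat coordinate of the first variable fixed.

Let $\chi$ be a cutoff function of $h$, equal to $1$ for $h\leq1$ and to $0$ for $h\geq2$. Let $\phi\in\mathcal B$ act by $(x,y)\mapsto(\phi x,y)$ in flat coordinates, and define
\begin{equation}\label{eq:twist}
f_\phi=f+\chi\cdot(F\circ\phi-F),\qquad u_\phi=\theta+\chi\cdot(\theta\circ\phi-\theta).
\end{equation}
The correction terms are supported where $x\in U_1$ and $h\leq2$, and their $C^1$-norms are at most $C$.

\begin{LL}\label{lem:Lphi}
The pair $(f_\phi,u_\phi)$ is a marked generating function of a nearby Lagrangian $L_\phi$. The triple $f_\phi+\lambda\mu_iu_\phi$ is admissible for all $0<\lambda\leq\lambda_0$. Theorem \ref{thm:twist}(1) holds.
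\end{LL}

\begin{proof}
Fibrewise critical points with $x\in U_3$ and $h\leq3$ have $h<1$, and there $(f_\phi,u_\phi)$ is the pullback of $(f,\theta)$ by $\phi$. So $L_\phi$ is obtained from $L$ by applying the cotangent lift of $\phi^{-1}$ to the \emph{cluster}, by which we mean the part of $L$ over $U_3$ with $h<1$.

The corrections to the difference functions are supported in $\cF$. By \eqref{eq:fast}, critical points in this support lie in $\cK$, where the difference function is the pullback of the untwisted one. Hence embeddedness, (A1) and (A2) follow from the embeddedness of $L$ and from \eqref{eq:disj}.

The natural diffeomorphism $L\to L_\phi$ changes the projection to $M$ by $\phi^{-1}$ on the cluster. The linear homotopy from $\phi^{-1}$ to the identity then contracts the map to $\cS(M)$.
\end{proof}

Since $m(1)=0$ and $m(l)m(1-l)m(-1)\neq0$, Theorem \ref{thm:twist}(2) follows from the next result.

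\begin{PP}\label{prop:comp}
For each of the given families, and $\Lambda$ large,
\[
Z_{k,l}(f_{\phi_b},u_{\phi_b})=\pm\,m(k)\,m(l-k)\,m(-l)\int_D\Theta_{k,l},
\]
with a sign independent of the family. It suffices to take $\Lambda$ larger than a bound independent of $k$ and $l$.
\end{PP}

\subsection{Constructing a filling}

By Lemma \ref{lem:Lphi} we may take $\lambda=\lambda_0$. Extend \eqref{eq:twist} over $b\in D$ by multiplying the corrections by a radial cutoff. Write $f_{i,b}$ for the resulting triple, $g_{e,b}$ for its gains, and $g_e$ for the gains of the untwisted triple. Then $|g_{e,b}-g_e|\leq C$. On $\{h\leq1\}$, the extended $u$ is a function $\theta_b$ of $x$ alone.

Condition (A2) holds for all $b\in D$. Indeed, a critical point of $K_{ii}$ in the support of the corrections lies in $\cK$. There $\Lambda'\varrho'(h)\leq C$ for both variables. So $\max(h,0)=o(1)$, and $\Lambda'\varrho(h)=o(1)$ by convexity. The critical value is thus at most $2C_0+o(1)$ in absolute value. All Thom forms below are chosen very thin, depending on $\Lambda'$.

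\medskip\noindent\emph{Units.} Let $q:\Phi\to\Phi$ move points down the lines of the collar, within $\{h\geq1/4\}$. Choose it to be the identity on $\{h\leq1/4\}$ and near $\{h=3\}$, and to map $\{h\leq2\}$ into $\{h\leq1/2\}$. Let $\delta^\flat$ be a Thom form of $\{y'=q(y)\}$. Because it uses flat coordinates, it is defined for \emph{all} $x,x'\in\tilde U_3$.

Extend $q$ to a fibrewise map of $M\times\R^{n-1}$ as follows. Taper it to the identity over $U_3\setminus U_2$, and compose it with a radial retraction onto a large ball. This map does not increase any $f_{i,b}$. For every face, let $\delta$ be a Thom form of its graph which equals $\delta^\flat$ where $x\in U_2$ and $h(v)\leq2$. It satisfies the inequality for adapted units, for all $b\in D$.

\medskip\noindent\emph{The local part.} Let $\chi_U(x)$ be a cutoff function in $U_2$ equal to $1$ on $U_{3/2}$. For $e=ij$, put
\[
\psi=\chi_U(x)\,\chi(h(v_i))\,\chi(h(v_j')),\qquad\Gamma_e=\psi\,\delta_i^\flat\,\bar\delta_j^\flat.
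\]
On $\supp\Gamma_e$ we have
\begin{equation}\label{eq:locgain}
g_{e,b}\leq\lambda\mu_e\big(\theta_b(x')-\theta_b(x)\big)+4C_0+o(1).
\end{equation}
If one of the four fibre variables has $h\geq1$, we can subtract a positive multiple of $\Lambda'$ from the right-hand side.

Call a point \emph{cheap} if $g_e\geq-\Lambda^{1/4}$ there. Points which are not cheap satisfy $g_{e,b}<2\epsilon$ for all $b$. With $p_e$ from Theorem \ref{thm:borr}, the cheap points of $\supp p_e\Gamma_e$ have $h<1$ in all four variables.

\medskip\noindent\emph{The remainder.} Choose a vector field $\xi$ for the untwisted $K_e$ as in the proof of Lemma \ref{lem:adapted}, such that over $U_2$
\begin{equation}\label{eq:xi}
-dK_e(\xi)\geq\Lambda^{1/2}|dz(\xi)|\ \text{ on }\cF,\qquad-dK_e(\xi)\geq\Lambda^{1/2}|\xi|\ \text{ on }\cF\setminus\cK.
\end{equation}
These conditions are convex. They are satisfied on $\cK$ by $-\mu_e\partial_\theta$ in flat coordinates, and near $\cF\setminus\cK$ by $-\nabla K_e$, thanks to \eqref{eq:fast}. Define
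\[
\omega_e=\Delta\delta_i\bar\delta_j-d(p_e\Gamma_e),\qquad R_e=H_\xi\omega_e,\qquad P_e=p_e\Gamma_e+R_e.
\]
This is a presystem over $D$.

\begin{LL}\label{lem:rest}
The remainder $R_e$ has the following properties.
\begin{enumerate}
\item Near cheap points, it is the same as it would be for $\kappa_\pm=0$.
\item We have $g_{e,b}<2\epsilon$ on $\supp R_e$, for all $b\in D$.
\item Suppose that a cheap point of $\supp R_e$ has $x'\in U_1$, and that one of $h(v_i'),h(v_j')$ is at most $1$. Then the other exceeds $3/2$, and $d(x,x')=o(1)$.
\end{enumerate}
\end{LL}

\begin{proof}
We have $\omega_e=(1-\psi)\Delta\delta_i\bar\delta_j\pm d\psi\,p_e\delta_i^\flat\bar\delta_j^\flat$. No point of the second term at which $d\chi\neq0$ is cheap, and $\kappa_\pm$ vanishes where $d\chi_U\neq0$. This gives (1). The cheap points of $\supp\omega_e$ are of two kinds:
\begin{enumerate}
\item[(a)] points of $\supp\Delta\delta_i\bar\delta_j$ with $x\notin U_{3/2}$ or with $\max(h(v_i'),h(v_j'))>2$;
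\item[(b)] points of $\supp p^0_e\delta_i^\flat\bar\delta_j^\flat$ with $x\notin U_{3/2}$.
\end{enumerate}
Both kinds satisfy $g_{e,b}<2\epsilon$; for (b), use \eqref{eq:locgain}. In both, the point $(x',v_i',v_j')$ lies outside $\{x'\in U_{7/5},\ \max h\leq2\}$.

A cheap point of $\supp R_e$ is reached from one of these along a segment of the flow of $\xi$ on which $K_e$ drops by at most $2\Lambda^{1/4}$. By \eqref{eq:xi}, over $U_2$ the part of the segment in $\cF$ has length $o(1)$ in the $z$-direction, and the part in $\cF\setminus\cK$ has total length $o(1)$. So the segment avoids $\{x'\in U_{5/4},\ \max h\leq3/2\}$.

In particular, the segment meets the support of the corrections only in $\cF\setminus\cK$. There $\xi$ decreases the twisted difference functions too. This gives (2).

In the situation of (3), a ball of fixed radius about the end of the segment lies in $\cF\setminus\cK$. So the whole segment has length $o(1)$, and it starts at a point of kind (a).
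\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
Over $\partial D$ we have $g_{e,b}<2\epsilon$ on $\supp P_e$, by \eqref{eq:locgain}, Theorem \ref{thm:borr}(2) and Lemma \ref{lem:rest}(2). Over the translates of $\cN$, the same inequality holds for all $b\in D$. Indeed, near $x'=t^cx$, either $\mu_ec>0$ and $p_e$ vanishes, or \eqref{eq:locgain} applies with $\mu_ec\leq0$. By Remark \ref{rem:dumb} we obtain a filling whose dumbbells vanish.

It remains to compute the theta term. On its support the three shifted gains have positive sum, by \eqref{eq:gain}, and each is at most $C$. So all three factors are evaluated at cheap points. There
\[
P_e=(p^0_e\Gamma_e+R_e)+\kappa_e\Gamma_e,
\]
where $\kappa_e=p_e-p_e^0$. The bracket satisfies $g_e<2\epsilon$ on its support, so the product of the three brackets is zero.

Every other term has a factor $\kappa_e\Gamma_e$. This forces $x,x'\in U_1$, and $h<1$ for both faces of $e$. Suppose that another factor is a remainder. By Lemma \ref{lem:rest}(3), the third face has $h(v')>3/2$, so the last factor is a remainder too. Then $x$ is close to $t^cx'$ for two different values of $c$, which is impossible. Since the product of the three $p_e^0$ vanishes, the theta term equals
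\[
\int(p_+\Gamma_{12})^k\,(p_+\Gamma_{23})^l\,(p_-\Gamma_{31}).
\]

We integrate first over the two variables of one face. The integrand is the product of two forms $\delta^\flat$ running in opposite directions, and the cutoffs equal $1$ on its support. The integral is therefore the intersection number of the two graphs. Up to a fixed sign, this is the fixed point index of the $a$th power of the monodromy, composed with the inward maps $q$. It equals the Lefschetz number $m(a)$. The faces $1,2,3$ have $a=k$, $l-k$, $-l$ respectively. The remaining integral is $\Theta_{k,l}$.
\end{proof}

This completes the proof of Theorem \ref{thm:twist}.

\section{Dimension four}\label{sec:four}

In this section $n=4$ and $D=[0,1]$. A family over $\partial D$ is a pair $\ba,\ba'$ of marked generating functions, and we write $Z_{k,l}(\ba,\ba')$. Concatenating fillings shows that
\[
Z_{k,l}(\ba,\ba')+Z_{k,l}(\ba',\ba'')=Z_{k,l}(\ba,\ba''),
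\]
and that all three terms are defined if two of them are. We extend Proposition \ref{prop:sym} from the zero section to other Lagrangians.

\begin{TT}\label{thm:four}
If $\ba$ and $\ba'$ generate the same nearby Lagrangian $L$, and $Z_{k,l}(\ba,\ba')$ is defined, then $Z_{l,k}(\ba,\ba')=-Z_{k,l}(\ba,\ba')$.
\end{TT}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) from Theorem \ref{thm:four}]
Apply Theorem \ref{thm:twist} to the classes $j\gamma_3$ for $0\leq j\leq J$. We obtain Lagrangians $L_j$ with marked generating functions $\ba_j$, such that
\[
Z_{1,3}(\ba_j,\ba_{j'})=0,\qquad Z_{3,1}(\ba_j,\ba_{j'})=\pm(j'-j)m_3.
\]
If $L_j$ is Hamiltonian isotopic to $L_{j'}$, use Theorem \ref{thm:lift} to transport $\ba_j$ to a marked generating function of $L_{j'}$. The invariants do not change, so Theorem \ref{thm:four} gives $j=j'$. As $J$ is arbitrary, $\pi_0\cL(M)$ is infinite.
\end{proof}

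By additivity, it suffices to prove Theorem \ref{thm:four} when only the generating function changes, and when only the marking changes. Below, $o(\cdot)$ refers to $\lambda\to0$.

\subsection{Changing the generating function}

\begin{LL}
If $\ba=(f,u)$ and $\ba'=(f',u)$ generate the same marked Lagrangian, then $Z_{k,l}(\ba,\ba')$ is defined and equals zero.
\end{LL}

\begin{proof}
Call a closed $N$-form on $D\times M\times\R^N\times\R^N$ a \emph{kernel} if it runs from $v$ to $v'$ and is normalised like a unit. Kernels compose, by integration over the middle variable.

Let $\cP$ be a presystem and let $\alpha,\alpha'$ be kernels, given for each face. Form the presystem $\alpha\cP\alpha'$ by precomposing with $\alpha'$ and postcomposing with $\alpha$ in every face. Its theta term depends only on $\cP$ and the composite $\alpha'\alpha$. Its tadpoles have the form $\alpha\tau^\circ_\nu\alpha'$, where $\tau_\nu^\circ$ also depends only on $\cP$ and $\alpha'\alpha$. If we take primitives $\alpha S_\nu^\circ\alpha'$ with $dS_\nu^\circ=\tau_\nu^\circ$, then $\zeta_{k,l}$ depends only on $\cP$, $\alpha'\alpha$ and the $S_\nu^\circ$.

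Normalise $f=f'$ on $L$. The critical values of $f_i'(x,v')-f_i(x,v)$ are then $o(\lambda)$. Pushing $\delta^0$ down the gradient flow of this function gives a kernel $\sigma$ on whose support it is less than $\lambda/100$. In the same way we get kernels $\sigma'$ from $f'$ to $f$, and $\sigma_0$ from $f$ to itself. Let $\cP$ be a constant presystem adapted to $\ba$, with all gains less than $\lambda/100$. It exists because the only critical value of $K_{ii}$ is zero.

Choose kernels $\alpha,\alpha'$ over $D$ which equal $\sigma_0,\sigma_0$ at $0$ and $\sigma,\sigma'$ at $1$. Consider the presystems
\[
(\alpha\sigma_0)\,\cP\,\alpha'\qquad\text{and}\qquad\sigma_0\,\cP\,(\alpha'\alpha).
\]
They have the same composite $\alpha'\alpha\sigma_0$, and hence the same $\tau_\nu^\circ$. Over $\partial D$, let $S_\nu^\circ$ be the flow primitives. Then the first presystem is adapted to $\ba$ at $0$ and to $\ba'$ at $1$. The second is adapted to $\ba$ at both ends.

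By Proposition \ref{prop:Z}(3), the second can be completed to a filling. Composition with kernels is an isomorphism on cohomology, by the Thom isomorphism. So the $S_\nu^\circ$ extend over $D$. We obtain two fillings with the same $\zeta_{k,l}$, and therefore $Z_{k,l}(\ba,\ba')=Z_{k,l}(\ba,\ba)=0$.
\end{proof}

\subsection{Changing the marking}

Now fix $f$, and let $u_0,u_1$ be markings. Put $u_s=(1-s)u_0+su_1$ for $s\in D$. The triples $f+\lambda\mu_iu_s$ satisfy (A2) for all $s$, and (A1) for $s=0,1$. We localise the theta term to $L$, by the method of Section \ref{sec:twist}.

\medskip\noindent\emph{A presystem.} Near the Morse--Bott locus $\Sigma\cong L$ of $K=f(x,v_i)-f(x,v_j)$, choose coordinates $(y,r_+,r_-)$ with $y\in L$ and $K=|r_+|^2-|r_-|^2$. The two eigenbundles are trivial of rank $N$. Indeed, the normal bundle of $\Sigma$ in $\{v_i=v_j\}$ is trivialised by $\partial_vf$, it is isotropic, and so it projects isomorphically to both.

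Fix a thin Thom form $\Delta_L$ for $L$. Call two points \emph{close} if their distance is at most a small multiple of its radius. Choose forms $p_\pm$ on $D\times\tilde L\times\tilde L$ with $dp_\pm=\Delta_L$, with $\pm(\theta'-\theta)$ bounded above on their supports, and equal to $H_{\mp\nabla u_s}\Delta_L$ for $s=0,1$.

All other Thom forms are very thin compared with $\lambda$. Use the units $\beta(v'_+-q(v_+))\,\beta(v_--q(v'_-))$, where $q$ is a radial retraction onto a large ball. Near $\Sigma$, the form $\Delta\delta_i\bar\delta_j$ is a Thom form of the diagonal. It is cohomologous there, by a primitive with equally thin support, to the member $a=1$ of the homotopy
\[
\Delta_L\,\beta(r'_+-ar_+)\,\beta(r_--ar'_-),\qquad a\in[0,1].
\]
Integrating over $a$ gives a form $\eta$ with $d\eta=\Delta\delta_i\bar\delta_j-\Delta_L\beta(r'_+)\beta(r_-)$. Let $\chi(r_+,r'_-)$ be a cutoff function at the origin, and let $\xi$ be a vector field for $K_e$ at $s=0$, as in Lemma \ref{lem:adapted}. Away from $\Sigma$, choose $\xi$ to decrease $K$ at a rate independent of $\lambda$. Put
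\[
\Gamma=\chi\,\beta(r'_+)\,\beta(r_-),\qquad R_e=\chi\eta+H_\xi\big(\Delta\delta_i\bar\delta_j-d(p_e\Gamma+\chi\eta)\big),\qquad P_e=p_e\Gamma+R_e.
\]

Call a point \emph{cheap} if $g_e\geq-\lambda^{1/2}$. Cheap points of $\supp p_e\Gamma$ have $r,r'=o(1)$, so their gain is at most $\lambda\mu_e(u_s(y')-u_s(y))+o(\lambda)$.

At cheap points of $\supp R_e$, the primed and unprimed points are close. For $\chi\eta$ this holds because $K$ drops by $(1-a^2)(|r_+|^2+|r'_-|^2)$. For the other term, the flow starts from a close pair at a definite distance from $\Sigma$, and so it travels a distance $o(1)$. In both cases $K$ increases by at most $o(\lambda)$. Hence $g_e<2\epsilon$ on $\supp R_e$ for all $s$, and the presystem is adapted for $s=0,1$.

\medskip\noindent\emph{Removing the tadpoles.} Assume that $Z_{k,l}$ is defined, and complete the presystem to a filling by Proposition \ref{prop:Z}(3). Let $\nu$ be a corner and $\varpi$ a closed $2$-form on $M$. The product $S_\nu\delta_{e'',o}$ vanishes for $s=0,1$, by the gain inequalities. So Stokes' theorem gives
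\[
0=\int_D\int\tau_\nu\,\delta_{e'',o}\,\varpi=\pm\int_D\int\Delta\,\delta_{e,i}\,\delta_{e'',o}\,P_{e'}^{c'}\,\varpi=\pm\int_{D\times L}p_{e'}^{c'}\big|_{y=y'}\,\varpi.
\]
For the last equality, note that the first three factors form a Thom form of the diagonal. On its support $g_{e'}^{c'}\geq\lambda-o(\lambda)$, so $R_{e'}$ does not contribute. On the diagonal, $\Gamma$ is a Thom form of $\Sigma$.

Since $L\to M$ is a homotopy equivalence \cite{AK}, the class of $p_{e'}^{c'}|_{y=y'}$ in $H^3(D\times L,\partial D\times L)$ vanishes. We can therefore change $p_\pm$ by exact forms, relative to $\partial D$, so that $p_+^k$, $p_+^l$, $p_-^{-k}$ and $p_-^{-l}$ vanish on a neighbourhood of the diagonal containing all close pairs. We rebuild the presystem with these $p_\pm$, and use it for both $(k,l)$ and $(l,k)$.

In a tadpole or a dumbbell, the variable of an inner face returns to its starting point. So at cheap points where $p_e\Gamma$ contributes, $y$ and $y'$ agree up to the shift and an error $o(1)$. For the tadpoles such points no longer exist. Hence $\tau_\nu$ satisfies the adapted inequality for all $s$, and we let $S_\nu$ be its flow primitive. In a dumbbell, the contribution of $R_{e''}$ vanishes as in Lemma \ref{lem:adapted}. So does that of $p_{e''}\Gamma$, because the unshifted gains on the three factors are at most $-\lambda/4$, $o(\lambda)$ and $o(\lambda)$, and must sum to zero.

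\medskip\noindent\emph{The theta term.} All three factors are evaluated at cheap points. Suppose that one of them is a remainder $R_e$, and choose a corner $(e,e',e'')$. The ends of the edge $e$ are close. So the ends of $e'$ are close after the shift $c'$, and both $R_{e'}$ and $p_{e'}\Gamma$ vanish there. Only the product of the three terms $p_e\Gamma$ survives.

At the unprimed vertex, this product contains the three factors $\beta(r_-)$. They force each of the three functions $K$ to be at least $-o(\lambda)$. These functions sum to zero, so all the coordinates $r_\pm$ are $o(1)$. The product of the three factors is therefore a closed $3N$-form supported near the copy of $L$ in $M\times\R^{3N}$, which has codimension $3N$. Its normal integral is a constant. The same holds at the primed vertex.

At each vertex, the three coordinates $y$ are retractions to $L$. Deform them to a common retraction by a short homotopy. By Stokes' theorem the integral is unchanged: the product $p_+^kp_+^lp_-$ remains closed by our normalisation, and it vanishes for $s=0,1$. We conclude that
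\[
Z_{k,l}=c\int_D\int_{\tilde L\times\tilde L}p_+^k\,p_+^l\,p_-,
\]
where $c$ is the same for $(k,l)$ and $(l,k)$. As $p_+$ is a $3$-form, exchanging $k$ and $l$ changes the sign. This proves Theorem \ref{thm:four}, and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{ACGK}

\bibitem[ACGK]{ACGK} M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025), 949--1011.

\bibitem[AK]{AK} M.~Abouzaid and T.~Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem[Bru]{Bru} M.~Brunella, \emph{On a theorem of Sikorav}, Enseign. Math. 37 (1991).

\bibitem[BG1]{BG} R.~Budney and D.~Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem[BG2]{BG2} R.~Budney and D.~Gabai, \emph{On the automorphism groups of hyperbolic manifolds}, arXiv:2303.05010.

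\bibitem[CP]{CP} S.~Courte and N.~Porcelli, \emph{On the parametrised Whitehead torsion of families of nearby Lagrangian submanifolds}, arXiv:2506.06110.

\bibitem[EG]{EG} Y.~Eliashberg and M.~Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser.~2, 186 (1998).

\bibitem[Fuk]{Fuk} K.~Fukaya, \emph{Morse homotopy and Chern--Simons perturbation theory}, Comm. Math. Phys. 181 (1996).

\bibitem[Hae]{Hae} A.~Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. 36 (1961).

\bibitem[Kon]{Kon} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.

\bibitem[KT]{KT} G.~Kuperberg and D.~Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem[Les]{Les} C.~Lescop, \emph{On the cube of the equivariant linking pairing for knots and 3-manifolds of rank one}, arXiv:1008.5026.

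\bibitem[OAI]{OAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[Sik]{Sik} J.-C.~Sikorav, \emph{Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne}, Comment. Math. Helv. 62 (1987).

\bibitem[T4]{T4} \emph{Infinitely many nonisotopic symplectic forms on the four-torus}, arXiv:2612.10462.

\bibitem[Th\'e]{The} D.~Th\'eret, \emph{A complete proof of Viterbo's uniqueness theorem on generating functions}, Topology Appl. 96 (1999).

\bibitem[Wat]{Wat} T.~Watanabe, \emph{Theta-graph and diffeomorphisms of some 4-manifolds}, arXiv:2005.09545.

\bibitem[Wit]{Wit} E.~Witten, \emph{Chern--Simons gauge theory as a string theory}, The Floer Memorial Volume, Birkh\"auser, 1995.

\end{thebibliography}

\end{document}
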